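\documentclass[a4paper,oneside,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Mb}{\mathbb M}
\newcommand{\Ind}{\mathbf 1}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\e}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\II}{\mathrm{II}_1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nn}[1]{\|#1\|_{\infty\to1}}

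\title{Khintchine inequalities and the isomorphic rigidity of noncommutative $L_p$-spaces for $p<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $0<p<1$ and let $\M$, $\N$ be $\II$ factors. We prove that every bounded linear operator from $L_p(\M)$ to $L_p(\N)$ is a limit, uniformly on the unit ball of $\M$, of sums of weighted homomorphisms and antihomomorphisms. It follows that a nonzero operator exists if and only if $\M$ or $\M^{\op}$ embeds into an amplification of $\N$. Moreover, $L_p(\M)$ is complemented in a finite power of $L_p(\N)$ if and only if such an embedding exists with finite index. In particular, the hyperfinite $\II$ factor is determined by the isomorphism class of its $L_p$-space, and we obtain the complete isomorphic classification of the $L_p$-spaces of McDuff factors. The proof starts from a Khintchine inequality of order two below $L_1$.
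\end{abstract}

\noindent\textbf{Keywords:} Khintchine inequalities, noncommutative integration, quasi-Banach spaces, $\II$ factors.

\section{Introduction}

How much of a von Neumann algebra can be recovered from its $L_p$-space, regarded only as a topological vector space? This paper answers that question for $\II$ factors and $0<p<1$. The space determines the factor up to amplification, finite index and anti-isomorphism.

The isometric version of the question is well understood through the work of Yeadon \cite{Yea} and Sherman \cite{She}. For isomorphisms, Haagerup, Rosenthal and Sukochev \cite{HRS} classified the $L_p$-spaces of hyperfinite semifinite algebras, and Sukochev and Xu \cite{SX} obtained non-embedding results for $p<1$; see also the survey \cite{PX}. The invariants in \cite{HRS,SX} are sensitive to the type of the algebra and do not separate one $\II$ factor from another. On the other hand, operators on commutative $L_p$-spaces are very rigid when $p<1$. Kalton \cite{Kal78}, following Kwapie\'n's theorem for $L_0$ \cite{Kwa}, showed that they are sums of weighted composition operators. Our main result is an analogue of Kalton's theorem, stated as an approximation theorem, in which point maps are replaced by homomorphisms and antihomomorphisms. We know of no earlier result of this kind for $\II$ factors.

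The proof begins with Khintchine inequalities. They are due to Lust-Piquard \cite{LP} and Lust-Piquard and Pisier \cite{LPP} for $p\ge1$, and Haagerup and Pisier \cite{HP} treated products of variables. Pisier and Ricard \cite{PR} reached $p<1$. Our starting point is the work of Cadilhac \cite{Cad}, who showed that a single decomposition into a row and a column can be controlled at all scales by the $K$-functional of the random sum. We need a statement in that spirit for double sums. A weak one suffices, and we deduce it from the $L_1$ case. Of the four terms that it produces, the row and the column turn out to be negligible. The other two give factorisations
\begin{equation}\label{eq:intro}
T(ab)=A(a)B(b)+B'(b)A'(a),
\end{equation}
which resemble the decompositions of polynomial matrices of low rank in \cite{EGOW}.

The main difficulty is to pass from \eqref{eq:intro} to homomorphisms. The two terms need not be functions of the product $ab$, and we cannot average over the unitary group of a non-amenable factor. For example, every derivation into $\M\overline\otimes\M^{\op}$ has the form \eqref{eq:intro}, and it is a theorem of Popa and Vaes \cite{PV} that continuous derivations into the operators affiliated with that algebra are inner. We replace averaging by an extremal argument. Along random unitaries $a,b$ for which \eqref{eq:intro} is most expensive, all economical factorisations have the same shape. A reproducing formula carries this information back to $T$, and the convexity argument behind Popa's intertwining theorem \cite{Pop} completes the proof.

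Section \ref{sec:prelim} contains the notation and the precise statements. The Khintchine inequality is proved in Section \ref{sec:kh} and the structure theorem in Section \ref{sec:main}. Section \ref{sec:class} deals with the classification, and Section \ref{sec:tech} collects the proofs of three technical lemmas.

\section{Preliminaries}\label{sec:prelim}

\subsection{Noncommutative integration}

Throughout, $0<p<1$, $\M$ is a $\II$ factor with unitary group $\U(\M)$, and $\N$ is a von Neumann algebra with a faithful normal tracial state. Both traces are denoted by $\tau$. Rectangular matrices over $\N$ are measured with $\Tr=\tau\otimes\mathrm{tr}$, where $\mathrm{tr}$ is not normalised. An \emph{amplification} of a factor $\N$ is a nonzero corner of some $\Mb_d(\N)$. The letter $C$ stands for a constant that depends only on $p$ and may vary.

We write $\mu_t(x)$ for the generalised singular numbers of $x$, and $\rk x$ for the trace of the support of $|x|$. We use the following standard facts \cite{FK,PX}. One has $\mu_{s+t}(x+y)\le\mu_s(x)+\mu_t(y)$. For $0<r\le1$ and $0<t\le\infty$, the functional $x\mapsto\int_0^t\mu(x)^r$ is subadditive, and
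\[
\|x\|_r^r\le(\rk x)^{1-r}\|x\|_1^r .
\]
For the same $r$, the map $x\mapsto\Tr x^r$ is increasing and concave on positive operators. An operator bounded on $L_p$ and on $L_2$ is bounded on $L_1$, by real interpolation. For a linear map $S:\M\to L_1(\N)$, the Russo--Dye theorem gives
\[
\nn S=\sup_{u\in\U(\M)}\|S(u)\|_1 .
\]

By a \emph{limit} of a bounded family in $L_1(\N)$, we mean the normal part of its weak-$*$ limit in $\N^*$ along an ultrafilter. This operation is linear. It preserves positivity and upper bounds on $L_1$-norms, also for matrices of a fixed size.

\subsection{Random unitaries and kernels}

A \emph{random unitary} is a map $a:I\to\U(\M)$, where $I$ is a finite probability space without null points. Random unitaries denoted by different letters are independent. We often omit the variable.

To a kernel $k:I\times J\to L_1(\N)$ we attach the $I\times J$ matrix $[k]$ with entries $\sqrt{\Pb(i)\Pb(j)}\,k(i,j)$, and the $J\times I$ matrix $[k]^\top$ with the same entries. Set
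\[
\langle k,l\rangle=\E\,\tau(k^*l)=\Tr([k]^*[l])=\Tr\big(([k]^{\top})^*[l]^\top\big).
\]
The letters $A,B'$ denote functions whose values are rows over $L_2(\N)$, and $B,A'$ denote functions whose values are columns. We write $\bA$ for the matrix with rows $\sqrt{\Pb(i)}A(i)$ and $\bB$ for the matrix with columns $\sqrt{\Pb(j)}B(j)$, and similarly for $\bA',\bB'$. Thus
\[
[A(i)B(j)]=\bA\bB,\qquad [B'(j)A'(i)]^\top=\bB'\bA',\qquad \|\bA\|_2^2=\E\|A\|_2^2 .
\]
By polar decomposition, any matrix $X$ over $L_1(\N)$ is a product $\bA\bB$ with $\bA^*\bA=\bB\bB^*=|X|$. Expanding squares shows that, for a contraction $V$,
\begin{equation}\label{eq:defect}
\max\big(\|\bA-V\bB^*\|_2^2,\|\bB-\bA^*V\|_2^2\big)\le\|\bA\|_2^2+\|\bB\|_2^2-2\re\Tr(V^*\bA\bB).
\end{equation}
Passing from $\N$ to $\N^{\op}$ exchanges primed and unprimed objects. We refer to this as \emph{symmetry}.

For each $n$, fix a unital copy of $\Mb_n$ in $\M$ with matrix units $e_{kl}$, and a finite irreducible group $W_n$ of unitaries of $\Mb_n$. The letters $w,w'$ denote uniform random elements of $W_n$. By Schur's relations, the functions $\sqrt n\,w_{kl}$ are orthonormal. When $w$ multiplies a row or a column of length $nd$, it acts as the scalar matrix $w\otimes1_d$. Its transpose is $w^\top$. For an $n\times n$ block matrix $Z$, we have $\E\,w^*Zw=\frac1n\,1\otimes\sum_kZ_{kk}$.

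The next lemma says that the two orders of multiplication are almost orthogonal.

\begin{lemma}\label{lem:orth}
\begin{enumerate}
\item[i.] Let $\pi$ be a $*$-homomorphism and $\sigma$ a $*$-antihomomorphism from $\Mb_n$ to matrices over $\N$. Then $\E\,\pi(w)^*Z\sigma(w)$ and $\E\,\sigma(w)Z\pi(w)^*$ have $L_2$-norm at most $\|Z\|_2/n$.
\item[ii.] Let $\hat A(i)$ be rows and $\hat B(j)$ be columns, all of operator norm at most $K$. For arbitrary functions $A'(i,w)$ and $B'(w',j)$,
\[
|\langle \hat Aww'\hat B,\,B'A'\rangle|\le\frac{K^2}n\|\bA'\|_2\|\bB'\|_2 .
\]
\end{enumerate}
\end{lemma}

\subsection{Overview of the results}

\begin{definition}
A map $\M\to\N$ is \emph{elementary} if it is a finite sum of maps $x\mapsto\alpha\pi(x)\beta$. Here $\pi:\M\to\Mb_d(\N)$ is a $*$-homomorphism or a $*$-antihomomorphism, not necessarily unital, $\alpha$ is a row over $\N$, and $\beta$ is a column over $\N$.
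\end{definition}

By uniqueness of the trace, $\Tr\circ\pi$ is a multiple of $\tau$. So $\pi$ is normal, and elementary maps are bounded on every $L_r$. Our main theorem is a converse.

\begin{theorem}\label{thm:structure}
Let $0<p<1$ and let $T:L_p(\M)\to L_p(\N)$ be a bounded linear operator. For every $\e>0$ there is an elementary map $T_0$ such that
\[
\|T(x)-T_0(x)\|_p\le\e\|x\|_\infty\qquad(x\in\M).
\]
\end{theorem}

No positivity, complete boundedness or approximation property is assumed. The theorem converts questions about the spaces into questions about the factors.

\begin{theorem}\label{thm:embed}
Let $0<p<1$ and let $\M,\N$ be $\II$ factors. The following are equivalent.
\begin{enumerate}
\item[i.] There is a nonzero bounded operator from $L_p(\M)$ to $L_p(\N)$.
\item[ii.] $L_p(\M)$ is isomorphic to a subspace of $L_p(\N)^k$ for some integer $k$.
\item[iii.] $\M$ or $\M^{\op}$ is isomorphic to a subfactor of an amplification of $\N$.
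\end{enumerate}
\end{theorem}

Call $\M$ \emph{commensurable} with $\N$ if it is isomorphic to a subfactor of finite index in an amplification of $\N$. This relation is symmetric, by the basic construction \cite{Jon}.

\begin{theorem}\label{thm:iso}
Let $0<p<1$ and let $\M,\N$ be $\II$ factors. The following are equivalent.
\begin{enumerate}
\item[i.] $L_p(\M)$ is isomorphic to a complemented subspace of $L_p(\N)^k$ for some integer $k$.
\item[ii.] $\M$ or $\M^{\op}$ is commensurable with $\N$.
\end{enumerate}
Suppose that each of the two factors is isomorphic to its $2\times2$ and $3\times3$ matrix algebras, as is the case for McDuff factors. Then these conditions hold if and only if $L_p(\M)$ and $L_p(\N)$ are isomorphic.
\end{theorem}

Let $R$ be the hyperfinite $\II$ factor.

\begin{corollary}\label{cor:examples}
Let $0<p<1$.
\begin{enumerate}
\item[i.] If $\M\not\cong R$, every bounded operator from $L_p(\M)$ to $L_p(R)$ is zero. This applies to the free group factors.
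\item[ii.] Every bounded operator from $L_p(L(SL_3(\mathbb Z)))$ to $L_p(L(\mathbb F_2))$ is zero.
\item[iii.] Among $\II$ factors with separable predual, for every $\N$ there is an $\M$ such that every bounded operator from $L_p(\M)$ to $L_p(\N)$ is zero. The $L_p$-spaces of these factors fall into uncountably many isomorphism classes.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem \ref{thm:embed} is false for $p\ge1$, where there are operators of rank one. We obtain no information on the isomorphic classification in that range.
\end{remark}

\section{A Khintchine inequality of order two below $L_1$}\label{sec:kh}

\subsection{The inequality}

Let $x=(x_{ij})$ be a finite array in $L_1(\N)$. Put $Gx=\sum\e_i\e_j'x_{ij}$, where $\e_i,\e'_j$ are independent Rademacher variables. Norms and ranks of $Gx$ refer to the product trace. We arrange the array as a matrix in four ways: $\Theta_1x$ is the row of all its entries, $\Theta_2x$ is the column of all its entries, $\Theta_3x=(x_{ij})_{i,j}$, and $\Theta_4x=(x_{ij})_{j,i}$. Each value of $Gx$ is obtained by multiplying $\Theta_lx$ by a scalar row and a scalar column. Hence $\rk Gx\le\rk\Theta_lx$.

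The following inequality goes back to \cite{HP}. A short proof is included in Section \ref{sec:tech}.

\begin{lemma}\label{lem:L1}
Every array has a decomposition $x=x_1+x_2+x_3+x_4$ with $\sum_l\|\Theta_lx_l\|_1\le40\|Gx\|_1$.
\end{lemma}

\begin{proposition}\label{prop:kh}
There is $q\in(p,1)$, depending only on $p$, with the following property. If $s>0$, $\|Gx\|_1\le1$ and $\|Gx\|_p^p\le s^{1-p}$, then $x=x_1+x_2+x_3+x_4$ with
\[
\|\Theta_lx_l\|_1\le C,\qquad\|\Theta_lx_l\|_q^q\le Cs^{1-q}\qquad(1\le l\le 4).
\]
\end{proposition}

\begin{proof}
Put $\kappa=1/p-1$. Since $\mu_t(Gx)^p\le s^{1-p}/t$,
\begin{equation}\label{eq:tail}
\int_t^\infty\mu(Gx)\le\mu_t(Gx)^{1-p}\|Gx\|_p^p\le(s/t)^\kappa .
\end{equation}
Let $L=e^{1300}$. Choose $D\ge2L$ with $D^\kappa\ge2$ and $(2L/D)^\kappa\le1/4$. We construct arrays $x^{(r)}$, starting from $x^{(0)}=x$, such that
\[
\|Gx^{(r)}\|_1\le2^{-r},\qquad\rk G(x-x^{(r)})\le D^rs .
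\]

Apply Lemma \ref{lem:L1} to $x^{(r)}$, and let $Z$ be the direct sum of the moduli of the four resulting matrices. Put $\rho(\lambda)=\Tr\Ind_{(\lambda,\infty)}(Z)$ and $m(\lambda)=\Tr Z^2\Ind_{[0,\lambda]}(Z)$. Then
\[
\int_0^\infty\Big(\lambda\rho(\lambda)+\frac{m(\lambda)}\lambda\Big)\frac{d\lambda}\lambda=2\|Z\|_1\le80\cdot2^{-r}.
\]
Set $\eta=2^{-r}/16$. By the choice of $L$, there is a $\lambda$ such that $\lambda\rho(\lambda)+m(\lambda)/\lambda\le\eta$ and
\[
t:=\eta/\lambda\in\big[D^{r+1}s/(2L),\,D^{r+1}s/2\big].
\]
Split each of the four matrices according to whether its singular values exceed $\lambda$. Let $h^{(r)}_l$ be the arrays given by the upper parts, and put $x^{(r+1)}=x^{(r)}-\sum_lh_l^{(r)}$.

The upper parts have total rank at most $t$, so $\rk G(x-x^{(r+1)})\le2t\le D^{r+1}s$. Also $\|Gx^{(r+1)}\|_2\le2\sqrt{m(\lambda)}\le2\sqrt{\eta\lambda}$. Cutting the integral of $\mu(Gx^{(r+1)})$ at $3t$ and using \eqref{eq:tail}, we get
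\[
\|Gx^{(r+1)}\|_1\le\sqrt{3t}\cdot2\sqrt{\eta\lambda}+\int_t^\infty\mu(Gx)\le4\eta+(s/t)^\kappa\le2^{-r-1}.
\]
This completes the induction.

Put $x_l=\sum_rh_l^{(r)}$, so that $x=\sum_lx_l$. We have $\|\Theta_lh_l^{(r)}\|_1\le40\cdot2^{-r}$ and
\[
\|\Theta_lh_l^{(r)}\|_q^q\le(40\cdot2^{-r})^q(D^{r+1}s)^{1-q}.
\]
It remains to choose $q\in(p,1)$ with $D^{1-q}<2^q$ and to sum over $r$.
\end{proof}

\subsection{The local form of an operator}

We apply the proposition to elements of rank $1/n$. The resulting estimate for a double sum then has to be transferred to its diagonal. This needs an argument, since decoupling can fail below $L_1$ \cite{Kal05}.

\begin{proposition}\label{prop:local}
Let $T$ be a contraction from $L_r(\M)$ to $L_r(\N)$ for $r=p,1,2$. There is a sequence $\e_n\to0$, depending only on $p$, with the following property. For every $n$ and all random unitaries $a$ on $I$ and $b$ on $J$, there are $A(i),B(j),A'(i),B'(j)$, of length a multiple of $n$, such that:
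\begin{enumerate}
\item[i.] for every unitary $v\in\Mb_n$,
\[
\E\big\|T(avb)-AvB-B'v^\top A'\big\|_1\le\e_n;
\]
\item[ii.] $\Tr(Z+Z^q)\le C$ whenever $Z$ is one of the four matrices
\[
\E(Aw)^*(Aw),\quad\E(wB)(wB)^*,\quad\E(B'w^\top)^*(B'w^\top),\quad\E(w^\top A')(w^\top A')^* .
\]
\end{enumerate}
\end{proposition}

\begin{remark}\label{rem:cut}
For a projection $f\in\N$ and a unitary $u$, we have $\|T(u)-fT(u)f\|_1\le2\tau(1-f)^{1/2}$. So if we \emph{cut by $f$}, that is, pass to $fA,Bf,A'f,fB'$, then ii is preserved and the error in i grows by at most $2\tau(1-f)^{1/2}$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Consider the array
\[
x_{(i,k),(l,j)}=\sqrt{\Pb(i)\Pb(j)}\;T(a(i)e_{kl}b(j)).
\]
Then $Gx=T(\xi\eta)$, where
\[
\xi=\sum\e_{ik}\sqrt{\Pb(i)}\,a(i)e_{k1},\qquad\eta=\sum\e'_{lj}\sqrt{\Pb(j)}\,e_{1l}b(j).
\]
Here $\|\xi\|_2=\|\eta\|_2=1$ and $\rk\xi\eta\le1/n$. So Proposition \ref{prop:kh} applies with $s=1/n$.

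Factorise $\Theta_3x_3$ by polar decomposition and put $\Delta=|\Theta_3x_3|$. This gives rows $A_k(i)$ and columns $B_l(j)$ such that
\[
(x_3)_{(i,k),(l,j)}=\sqrt{\Pb(i)\Pb(j)}\,A_k(i)B_l(j),\qquad\E\sum_kA_k^*A_k=\E\sum_lB_lB_l^*=\Delta .
\]
Concatenate them into a row $A$ and a column $B$. The first two matrices in ii are equal to $\frac1n\,1\otimes\Delta$. They satisfy the required bound, because $\Tr\Delta\le C$ and $n^{1-q}\Tr\Delta^q\le C$. Define $A',B'$ from $x_4$ in the same way.

The error $y(v)=T(avb)-AvB-B'v^\top A'$ is linear in $v\in\Mb_n$, and its values at the matrix units are given by $x_1+x_2$. Let
\[
f=\Ind_{[0,1]}(|(\Theta_1x_1)^*|)\wedge\Ind_{[0,1]}(|\Theta_2x_2|).
\]
Then $\tau(1-f)\le Cn^{q-1}$ and $\E\sum_{k,l}\|fy(e_{kl})f\|_2^2\le Cn^{q-1}$. Fix a unitary $v$ and put $y_k=y(ve_{kk})$. The matrices $ve_{kk}$ are orthonormal for the Hilbert--Schmidt norm, so
\begin{equation}\label{eq:y2}
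\E\sum_k\|fy_kf\|_2^2\le Cn^{q-1}.
\end{equation}

We also claim that
\begin{equation}\label{eq:yq}
\E\sum_k\|y_k\|_q^q\le C .
\end{equation}
First, $\|T(ave_{kk}b)\|_q^q\le1/n$, by H\"older's inequality between $L_p$ and $L_1$. Next, let $Z_k$ be the $k$-th block of $Av$, so that $\sum Z_k^*Z_k=\sum A_k^*A_k$. By H\"older's inequality and concavity,
\[
\E\sum_k\|Ave_{kk}B\|_q^q\le\tfrac12\,\E\sum_k\big(\Tr(Z_k^*Z_k)^q+\Tr(B_kB_k^*)^q\big)\le n^{1-q}\Tr\Delta^q\le C .
\]
The primed term is symmetric, and \eqref{eq:yq} follows.

Interpolating between \eqref{eq:y2} and \eqref{eq:yq} gives
\[
\E\|fy(v)f\|_1\le\E\sum_k\|fy_kf\|_1\le Cn^{-(1-q)^2/(2-q)}.
\]
We conclude by cutting by $f$.
\end{proof}

\section{The structure of operators on $L_p$ for $p<1$}\label{sec:main}

\subsection{Main result and reduction}

In this section we prove the following statement.

\begin{theorem}\label{thm:main}
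Let $T$ be bounded from $L_r(\M)$ to $L_r(\N)$ for $r=p$ and $r=2$. For every $\e>0$ there is an elementary map $T_0$ with $\nn{T-T_0}\le\e$.
\end{theorem}

The assumption on $L_2$ is removed by a change of density in the manner of Nikishin and Maurey \cite{Nik,Mau}. A noncommutative Maurey factorisation for $p<1$ appears in \cite{PR}. The form that we need is proved in Section \ref{sec:tech}.

\begin{lemma}\label{lem:density}
Let $H$ be a Hilbert space and let $V:H\to L_p(\N)$ be bounded.
\begin{enumerate}
\item[i.] For every $\delta>0$ there is a projection $e$ with $\tau(1-e)\le\delta$ and $\|eV(h)e\|_2\le K_{p,\delta}\|V\|\|h\|$ for all $h\in H$. The constant depends only on $p$ and $\delta$.
\item[ii.] $\|V-eV(\cdot)e\|_{H\to L_p}$ tends to $0$ as $\tau(1-e)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Apply Lemma \ref{lem:density} to the restriction of $T$ to $L_2(\M)$. It gives a map $eT(\cdot)e$ that is bounded on $L_p$ and $L_2$, and is as close to $T$ as we wish as an operator from $L_2$ to $L_p$. Now apply Theorem \ref{thm:main} to this map.
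\end{proof}

For the rest of the section, $T$ is as in Theorem \ref{thm:main}, normalised to be a contraction on $L_p$, $L_1$ and $L_2$.

\subsection{A reproducing formula}

We first show that $T$ can be recovered from its values at products that begin and end with prescribed random unitaries. It is essential that the constant $K$ does not depend on these unitaries.

\begin{proposition}\label{prop:repro}
For every $\e>0$ there is $K\ge1$ with the following property. For all random unitaries $a,b$, there are random unitaries $g,h$ and $\N$-valued functions $c_r,d_r$ $(1\le r\le4)$, defined on the product of the four probability spaces and bounded by $K$, such that the operation
\[
\Rc S(x)=\sum_{r=1}^4\E\big[c_r\,S(agxhb)\,d_r\big]
\]
satisfies $\nn{T-\Rc T}\le\e$.
\end{proposition}

Note that $\nn{\Rc S}\le4K^2\nn S$, and that $\Rc$ preserves elementary maps.

\begin{proof}
We start with a one-sided formula. Let $b$ be defined on $J$, and let $i,j$ be independent points of $J$. We claim that there are an integer $n$ and functions $d,d'$ on $J\times W_n\times J$, bounded in terms of $\e$ and $p$ only, such that for every unitary $x$,
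\begin{equation}\label{eq:oneside}
\big\|T(x)-\E\big[T(xb(i)^*wb(j))\,d+d'\,T(xb(i)^*wb(j))\big]\big\|_1\le C\e .
\end{equation}

First let $x$ be a random unitary. Apply Proposition \ref{prop:local} to $xb(i)^*$ and $b(j)$. Write $\approx$ for an equality up to an error whose $L_1$-norm has expectation at most $C\e$. The integer $n$ will be large in terms of $\e$ and $\min_j\Pb(j)$, but independent of $x$. Taking $v=1$ and restricting to the event $i=j$, we get
\begin{equation}\label{eq:diag}
T(x)\approx A(x,i)B(i)+B'(i)A'(x,i).
\end{equation}

Let $k=B^*B+B'B'^*$, a function on $J$. Since $\int_0^\infty\E\,\tau(\Ind_{(L,\infty)}(k))\,dL\le C$, there is $L\in[1,\exp(C/\e^2)]$ such that $f=\Ind_{[0,L]}(k)$ satisfies $L\,\E\,\tau(1-f)\le\e^2$. The functions $\tilde B=Bf$ and $\tilde B'=fB'$ are bounded by $\sqrt L$. Multiply \eqref{eq:diag} by $f(i)$ on both sides. We have $f(i)T(x)f(i)\approx T(x)$, and
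\[
\E\|(1-f(i))A(x,i)\tilde B(i)\|_1\le\sqrt L\,(\E\,\tau(1-f))^{1/2}\|\bA\|_2\le C\e .
\]
Together with the symmetric estimate, this gives
\begin{equation}\label{eq:diag2}
T(x)\approx A(x,i)\tilde B(i)+\tilde B'(i)A'(x,i).
\end{equation}

The matrix $Q=\E(w\tilde B)(w\tilde B)^*$ commutes with $\Mb_n$, and $\Tr Q^q\le C$. Let $z=\Ind_{(\theta,\infty)}(Q)$, where $\theta^{1-q}=\e^2$. Then $\E\|(1-z)\tilde B\|_2^2=\Tr(1-z)Q\le C\e^2$. Define
\[
d(i,w,j)=\tilde B(j)^*w^*Q^{-1}z\tilde B(i),\qquad\|d\|_\infty\le L/\theta .
\]
We have
\[
\E_{w,j}\big[A(x,i)wB(j)\,d\big]=A(x,i)z\tilde B(i)\approx A(x,i)\tilde B(i).
\]
On the other hand, Lemma \ref{lem:orth}.i gives
\[
\big\|\E_w\big[B'(j)w^\top A'(x,i)\,d\big]\big\|_1\le\frac L{n\theta}\|B'(j)\|_2\|A'(x,i)\|_2 .
\]
Hence $\E_{w,j}[T(xb(i)^*wb(j))\,d]\approx A(x,i)\tilde B(i)$ for $n$ large. Define $d'$ by symmetry. In view of \eqref{eq:diag2}, inequality \eqref{eq:oneside} holds on average over $x$.

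The pairs $(d,d')$ bounded by $\exp(C/\e^2)/\theta$ form a weak-$*$ compact convex set that does not depend on the law of $x$. The left side of \eqref{eq:oneside} is convex and lower semicontinuous on this set. The minimax theorem therefore gives one pair that works for all unitaries $x$.

Put $h=b(i)^*w$. Applying the claim to $x\mapsto T(x^*)^*$ and $a^*$, we can likewise approximate $T(y)$ by $\E[T(agy)c+c'T(agy)]$, uniformly over unitaries $y$. Take the error here to be $\e$ divided by the bound on $d,d'$, and substitute $y=xhb$ in \eqref{eq:oneside}. This produces the four terms of $\Rc$.
\end{proof}

\subsection{Extremal pairs}

For random unitaries $a,b$, define
\[
F(a,b)=\inf\big\{\|[X]\|_1+\|[Y]^\top\|_1:\ T(ab)=X+Y\big\},\qquad\gamma=\sup_{a,b}F(a,b).
\]
Proposition \ref{prop:local} with $v=1$ and $n\to\infty$ shows that $\gamma\le C$. Indeed, for fixed $a,b$, the matrix of errors has a fixed size and tends to $0$. For two linear maps $T_1,T_2:\M\to L_1(\N)$, we also define
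\[
\gamma(T_1,T_2)=\sup_{a,b}\big(\|[T_1(ab)]\|_1+\|[T_2(ab)]^\top\|_1\big).
\]

\begin{lemma}\label{lem:uniform}
Let $E\subset\U(\M)$ be finite and let $\delta>0$. There are functions $A,B,A',B'$ on $E$ such that, for all $u,v\in E$,
\begin{gather*}
T(uv)=A(u)B(v)+B'(v)A'(u),\\
\|A(u)\|_2^2+\|A'(u)\|_2^2+\|B(v)\|_2^2+\|B'(v)\|_2^2\le2\gamma+\delta .
\end{gather*}
If $\gamma(T_1,T_2)$ is finite, there are likewise factorisations $T_1(uv)=A(u)B(v)$ and $T_2(uv)=B'(v)A'(u)$ with the bound $2\gamma(T_1,T_2)+\delta$.
\end{lemma}

\begin{proof}
To a factorisation attach the pair of functions $\|A\|_2^2+\|A'\|_2^2$ and $\|B\|_2^2+\|B'\|_2^2$ on $E$. Weighted concatenation shows that these pairs form a convex set. Integrate the two functions against two probability measures of full support on $E$, and add the results. By polar decomposition, the infimum of this sum over all factorisations is at most $2\gamma$. The minimax theorem gives the same bound for the infimum of the sum of the two maxima. The second statement has the same proof.
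\end{proof}

The next lemma shows that $\gamma$ is almost attained by testing against kernels of a special form.

\begin{lemma}\label{lem:test}
For every $\delta>0$ there are random unitaries $a,b$ and a constant $K_*\ge1$ with the following property. For arbitrarily large $n$, there are $\hat A(i),\hat B(j),\hat A'(i),\hat B'(j)$, of operator norm at most $K_*$, such that the kernels
\[
U=\hat Aww'\hat B,\qquad U'=\hat B'(ww')^\top\hat A'
\]
on $(I\times W_n)\times(W_n\times J)$ satisfy
\[
\|[U]\|_\infty\le1,\qquad\|[U']^\top\|_\infty\le1,\qquad\re\langle U+U',T(aww'b)\rangle\ge\gamma-\delta .
\]
\end{lemma}

\begin{proof}
It suffices to reach $\gamma-C\delta$. Fix $a,b$ with $F(a,b)\ge\gamma-\delta$. Apply Proposition \ref{prop:local} for each $n$, and put
\[
k_n=\sum_i(AA^*+A'^*A')(i)+\sum_j(B^*B+B'B'^*)(j).
\]
This sequence is bounded in $L_1(\N)$. Pass to a subsequence along which $\tau(k_n\Ind_{(L,\infty)}(k_n))$ converges for every integer $L$. The limits decrease with $L$. A diagonal argument thus gives a fixed $L$ and a sequence $L_n\to\infty$ such that $\tau(k_n\Ind_{(L,L_n]}(k_n))\le\delta^2$ for large $n$.

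Cut by $\Ind_{[0,L_n]}(k_n)$ and keep the same notation. By Remark \ref{rem:cut}, the error in Proposition \ref{prop:local}.i still tends to $0$. With $f=\Ind_{[0,L]}(k_n)$, write
\[
Aww'B=X+X_1,\qquad B'(ww')^\top A'=Y+Y_1,
\]
where $X=fAww'Bf$ and $Y=fB'(ww')^\top A'f$. The choice of $L$ gives $\|[X_1]\|_1+\|[Y_1]^\top\|_1\le C\delta$. Pinching onto the blocks where $ww'=1$ decreases $L_1$-norms. Hence
\begin{equation}\label{eq:XY}
\gamma-\delta\le\|[AB]\|_1+\|[B'A']^\top\|_1+o(1)\le\|[X]\|_1+\|[Y]^\top\|_1+C\delta+o(1).
\end{equation}

Let $\theta^{1-q}=\delta$. Let $[U]$ be the polar part of $[X]$, restricted to the singular values greater than $\theta$. Proposition \ref{prop:local}.ii and H\"older's inequality give $\|[X]\|_q^q\le C$, so
\[
\langle U,X\rangle\ge\|[X]\|_1-C\delta .
\]
To identify $U$, write $[X]=\bA\bB$, using the rows $fAw$ and the columns $w'Bf$. The matrices $P=\bA^*\bA$ and $Q=\bB\bB^*$ commute with $\Mb_n$ and have norm at most $L$. With $\varphi(t)=t^{-3/2}\Ind_{(\theta^2,\infty)}(t)$, we have
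\[
[U]=[X]\,\varphi(\bB^*P\bB)\,\bB^*P\bB=\bA s\bB,\qquad s=Q^{1/2}\varphi(Q^{1/2}PQ^{1/2})Q^{1/2}P .
\]
The matrix $s$ commutes with $\Mb_n$, and $\|s\|_\infty\le L^2\theta^{-3}$. So $U$ has the required form, with $\hat A=fAs$ and $\hat B=Bf$ bounded independently of $n$. Define $U'$ from $Y$ by symmetry.

By Lemma \ref{lem:orth}.ii, $\langle U,Y+Y_1\rangle$ and $\langle U',X+X_1\rangle$ tend to $0$. So does the pairing of the bounded kernel $U+U'$ with the error term. Finally, $|\langle U,X_1\rangle|+|\langle U',Y_1\rangle|\le C\delta$. We conclude by \eqref{eq:XY}.
\end{proof}

\subsection{Separating the two orders of multiplication}

We can now make each term of \eqref{eq:intro} a function of the product.

\begin{proposition}\label{prop:split}
For every $\e>0$ there are linear maps $T_1,T_2:\M\to L_1(\N)$ with $\gamma(T_1,T_2)<\infty$ and $\nn{T-T_1-T_2}\le2\e$.
\end{proposition}

\begin{proof}
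Let $K$ be given by Proposition \ref{prop:repro}. Fix a finite set $E\subset\U(\M)$ and $0<\delta<1$. Take the data of Lemma \ref{lem:test}, with $n$ so large that $K_*^4/n\le\delta$. Apply Proposition \ref{prop:repro} to $aw$ and $w'b$, obtaining $g,h,c_r,d_r$. Finally, let $A,B,A',B'$ be given by Lemma \ref{lem:uniform}, on a finite set containing all the unitaries at which they are evaluated below.

\emph{Dependence on $w$.} Let $t$ be a value of $gu$, with $u\in E$. Denote by $\bA_t,\bA'_t,\bB_t,\bB'_t$ the matrices attached to $A(awt)$, $A'(awt)$, $B(t^*w'b)$ and $B'(t^*w'b)$. For every such $t$,
\[
T(aww'b)=A(awt)B(t^*w'b)+B'(t^*w'b)A'(awt).
\]
Pair this identity with $U+U'$, and estimate the two mixed terms by Lemma \ref{lem:orth}.ii. We get
\[
\re\Tr([U]^*\bA_t\bB_t)+\re\Tr\big(([U']^\top)^*\bB_t'\bA_t'\big)\ge\gamma-C\delta .
\]
The squared $L_2$-norms of the four factors add up to at most $2\gamma+\delta$. By \eqref{eq:defect},
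\[
\|\bA_t-[U]\bB_t^*\|_2^2+\|\bA_t'-\bB_t'^*[U']^\top\|_2^2\le C\delta .
\]
In view of the form of $U$ and $U'$, this means that
\begin{equation}\label{eq:equiv}
A(awt)=\hat Aw\Lambda_t+\rho_t,\qquad A'(awt)=\Lambda_t'w^\top\hat A'+\rho'_t .
\end{equation}
Here $\Lambda_t,\Lambda_t'$ are constant matrices of $L_2$-norm at most $CK_*$, and $\E\|\rho_t\|_2^2+\E\|\rho'_t\|_2^2\le C\delta$.

\emph{Linear relations.} For $u,v\in E$, put $A_u=A(awgu)$ and $B_v=B(vhw'b)$, and define $A'_u,B'_v$ in the same way. Thus
\[
T(awg\,uv\,hw'b)=A_uB_v+B_v'A_u' .
\]
Let $f=\Ind_{[0,L]}\big(\sum_{v\in E}(B_v^*B_v+B_v'B_v'^*)\big)$. This random projection does not depend on $w$, and $\tau(1-f)\le C|E|/L$. Choose $L$, depending only on $E$, $\e$ and $p$, so that $8K^2\tau(1-f)^{1/2}\le\e$.

Suppose that $\sum\kappa_{uv}uv=0$ for some scalars $\kappa_{uv}$. Then
\[
Z:=\sum\kappa_{uv}fA_uB_vf=-\sum\kappa_{uv}fB_v'A_u'f .
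\]
So $\E\|Z\|_2^2$ is a linear combination of the numbers $\E\,\tau\big((fA_uB_vf)^*fB'_{v'}A'_{u'}f\big)$. We substitute \eqref{eq:equiv} in each of them. Since $B_vf$ and $fB'_{v'}$ are bounded by $\sqrt L$, discarding $\rho$ and $\rho'$ costs at most $CL\sqrt\delta$. What remains is the expectation of
\[
\Tr\Big((\Lambda_{gu}B_vf)^*\;\E_w\big[w^*(\hat A^*fB'_{v'}\Lambda'_{gu'})w^\top\big]\;\hat A'f\Big).
\]
By Lemma \ref{lem:orth}.i, its modulus is at most $CLK_*^4/n\le CL\delta$. Consequently, $\E\|Z\|_2^2\to0$ as $\delta\to0$, for fixed $E$ and $\kappa$.

\emph{Passing to the limit.} Define
\[
X_{uv}=\sum_r\E[c_rfA_uB_vfd_r],\qquad Y_{uv}=\sum_r\E[c_rfB'_vA'_ufd_r].
\]
These elements have three properties.
\begin{itemize}
\item $\|T(uv)-X_{uv}-Y_{uv}\|_1\le2\e$, by the reproducing formula and Remark \ref{rem:cut}.
\item $X_{uv}$ is the product of a row depending only on $u$ and a column depending only on $v$, both of $L_2$-norm at most $CK$. The same is true of $Y_{uv}$, with the roles of $u$ and $v$ exchanged.
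\item If $\sum\kappa_{uv}uv=0$, then $\sum\kappa_{uv}X_{uv}$ and $\sum\kappa_{uv}Y_{uv}$ tend to $0$ in $L_1(\N)$ as $\delta\to0$.
\end{itemize}
Take limits, first as $\delta\to0$ and then as $E$ increases to $\U(\M)$. By the third property, the limits of $X_{uv}$ and $Y_{uv}$ are of the form $T_1(uv)$ and $T_2(uv)$, for linear maps $T_1,T_2$ on $\M$. The second property gives $\gamma(T_1,T_2)\le CK^2$, and the first gives the required approximation.
\end{proof}

\subsection{Construction of the homomorphisms}

A second extremal argument produces completely positive maps, and hence homomorphisms into infinite matrices over $\N$.

\begin{proposition}\label{prop:dilate}
For every $\e>0$ there are a set $\Gamma$, a $*$-homomorphism $\pi$ and a $*$-antihomomorphism $\sigma$ from $\M$ to $\N\overline\otimes B(\ell_2(\Gamma))$, bounded rows $\alpha,\alpha'$ and bounded columns $\beta,\beta'$, such that
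\[
\nn{T-\alpha\pi(\cdot)\beta-\alpha'\sigma(\cdot)\beta'}\le3\e .
\]
\end{proposition}

\begin{proof}
Let $K$ be given by Proposition \ref{prop:repro}. By Proposition \ref{prop:split}, choose $T_1,T_2$ with $\nn{T-T_1-T_2}\le\e/(4K^2)$ and $\gamma'=\gamma(T_1,T_2)<\infty$. Given $0<\delta<1$, choose $a,b$ such that
\[
\|[T_1(ab)]\|_1+\|[T_2(ab)]^\top\|_1\ge\gamma'-\delta .
\]
The operation $\Rc$ attached to $a,b$ satisfies
\begin{equation}\label{eq:RT}
\nn{T-\Rc T_1-\Rc T_2}\le2\e .
\end{equation}

Put $H(x)=[T_1(axb)]$, and let $V$ be the polar part of $H(1)$. Define random linear maps $\phi$ and $\psi$ by
\[
\phi(x)(i)=\Pb(i)^{-1}(H(x)V^*)_{ii},\qquad\psi(x)(j)=\Pb(j)^{-1}(V^*H(x))_{jj}.
\]
Then define a linear map from $\M$ to $\Mb_2(L_1(\N))$ by
\[
\Psi_\delta(x)=\begin{pmatrix}\sum_r\E[c_r\phi(gxg^*)c_r^*]&\Rc T_1(x)\\ (\Rc T_1(x^*))^*&\sum_r\E[d_r^*\psi(h^*xh)d_r]\end{pmatrix}.
\]
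Since $\|H(u)\|_1\le\gamma'$ for every unitary $u$, these maps are bounded uniformly in $\delta$. We claim that their limit $\Psi$ as $\delta\to0$ is completely positive.

Fix a finite set $E\subset\U(\M)$. Take the factorisations of $T_1,T_2$ from Lemma \ref{lem:uniform}, on a sufficiently large finite set. Let $s,t$ range over the values of $gu$ and $h^*u$, for $u\in E$. Let $\bA_s$ and $\bB_t$ be attached to $A(as)$ and $B(t^*b)$, so that $\bA_s\bB_t=H(st^*)$. For $s=t$, this is a factorisation of $H(1)$, and the primed factors give a factorisation of $[T_2(ab)]^\top$. The choice of $a,b$ and \eqref{eq:defect} imply
\[
\|\bA_s-V\bB_s^*\|_2^2\le3\delta,\qquad\|\bB_s-\bA_s^*V\|_2^2\le3\delta .
\]
Therefore
\begin{equation}\label{eq:gram}
\|\bA_s\bA_t^*-H(st^*)V^*\|_1+\|\bB_s^*\bB_t-V^*H(st^*)\|_1=O(\sqrt\delta),
\end{equation}
with a constant depending only on $\gamma'$.

Let $\xi_u$ be the row obtained by concatenating the rows $c_rA(agu)$, over all $r$ and all points of the probability space, each multiplied by the square root of the probability of its point. Form a column $\eta_v$ from $B(v^*hb)d_r$ in the same way. Then $\xi_u\eta_v=\Rc T_1(uv^*)$. Taking diagonal entries in \eqref{eq:gram} shows that
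\[
\Big\|\Psi_\delta(uv^*)-\begin{pmatrix}\xi_u\\ \eta_u^*\end{pmatrix}\begin{pmatrix}\xi_v\\ \eta_v^*\end{pmatrix}^*\Big\|_1=O(K^2\sqrt\delta)\qquad(u,v\in E).
\]
Hence the matrix $(\Psi(uv^*))_{u,v\in E}$ is positive. Since $E$ is arbitrary and the unitaries span $\M$, the map $\Psi$ is completely positive.

Cut the entries of $\Psi$ by $f=\Ind_{[0,L]}(\Psi_{11}(1)+\Psi_{22}(1))$. We obtain a completely positive map into $\Mb_2(\N)$. By the Cauchy--Schwarz inequality, $\nn{\Psi_{12}-f\Psi_{12}f}\le\e/2$ for $L$ large. The Stinespring construction for Hilbert $\N$-modules \cite{Pas} gives $f\Psi_{12}(x)f=\alpha\pi(x)\beta$, with $\alpha,\pi,\beta$ as in the statement.

By symmetry, the limit of $\Rc T_2$ along the same ultrafilter is within $\e/2$ of a map $\alpha'\sigma(\cdot)\beta'$. We conclude by \eqref{eq:RT}.
\end{proof}

\subsection{Proof of the theorem in full generality}

It remains to replace infinite matrices by finite ones.

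\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\e>0$, let $K$ be given by Proposition \ref{prop:repro}, and put $\delta=\e/(4K^2)$. By Proposition \ref{prop:dilate}, $T$ is within $\delta$ of a map $\alpha\pi(\cdot)\beta+\alpha'\sigma(\cdot)\beta'$.

Let $z$ be the supremum of the projections of finite trace in $\N\overline\otimes B(\ell_2(\Gamma))$ that commute with $\pi(\M)$. These projections form an increasing net. After an arbitrarily small cut by a central projection of $\N$, each of them is equivalent to a projection in some $\Mb_d(\N)$. For such a projection $z_0$, the map $\alpha\pi(\cdot)z_0\beta$ is elementary. Its distance to $\alpha\pi(\cdot)z\beta$ is at most $\|\alpha\|_2\|(z-z_0)\beta\|_2$, which can be made arbitrarily small. Define $z'$ from $\sigma$ in the same way. We obtain an elementary map $S_0$ with $\nn{T-S_0-S}\le2\delta$, where
\[
S(x)=\alpha\pi(x)\beta_1+\alpha_1'\sigma(x)\beta',\qquad\beta_1=(1-z)\beta,\quad\alpha'_1=\alpha'(1-z').
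\]

Consider the closed convex hull in $L_2\oplus L_2$ of the pairs
\[
\big(\pi(u)\beta_1\beta_1^*\pi(u)^*,\ \sigma(u)^*\alpha_1'^*\alpha_1'\sigma(u)\big),\qquad u\in\U(\M).
\]
Its element of minimal norm is invariant under $\U(\M)$. The first component of this element is a positive element of $L_2$ that commutes with $\pi(\M)$ and is supported under $1-z$. Its spectral projections away from $0$ have finite trace, so they vanish by the definition of $z$. The second component is zero for the same reason.

There is thus a random unitary $b$ for which the expectation of the pair is as small as we wish. For every unitary $x$,
\[
\E\|\alpha\pi(xb)\beta_1\|_2^2\le\|\alpha^*\alpha\|_2\,\big\|\E\,\pi(b)\beta_1\beta_1^*\pi(b)^*\big\|_2,
\]
and similarly for $\sigma$. So we can arrange that $\E\|S(xb)\|_1\le\delta$ for all $x\in\U(\M)$.

Apply Proposition \ref{prop:repro} to $a=1$ and this $b$. Since $b$ is independent of $g$ and $h$, we have $\nn{\Rc S}\le4K^2\delta=\e$. The map $\Rc S_0$ is elementary, and
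\[
\nn{T-\Rc S_0}\le\nn{T-\Rc T}+\nn{\Rc(T-S_0-S)}+\nn{\Rc S}\le4\e .\qedhere
\]
\end{proof}

\section{Applications to the isomorphic classification}\label{sec:class}

In this section $\N$ is a $\II$ factor. Recall that $L_p(\M^{\op})$ is isometric to $L_p(\M)$, that $L_p(\Mb_d(\N))\cong L_p(\N)^{d^2}$, and that the $L_p$-space of a corner is complemented.

\begin{proof}[Proof of Theorem \ref{thm:embed}]
These remarks give iii $\Rightarrow$ ii, and ii $\Rightarrow$ i is clear. Assume i. Since $\M$ is dense in $L_p(\M)$, Theorem \ref{thm:structure} gives a nonzero elementary map. So there is a nonzero $*$-homomorphism or $*$-antihomomorphism $\pi:\M\to\Mb_d(\N)$. It embeds $\M$ or $\M^{\op}$ into $\pi(1)\Mb_d(\N)\pi(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
\emph{ii $\Rightarrow$ i.} Let $\M\subset\mathcal P$ have finite index, with conditional expectation $\mathcal E$ and Jones projection $e$. In the basic construction, $eye=\mathcal E(y)e$ and $\|\mathcal E(y)e\|_p^p=[\mathcal P:\M]^{-1}\|\mathcal E(y)\|_p^p$. So $\mathcal E$ is bounded on $L_p(\mathcal P)$, and i follows.

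\emph{i $\Rightarrow$ ii.} Replacing $\N$ by $\Mb_k(\N)$, we have bounded operators $T:L_p(\M)\to L_p(\N)$ and $S:L_p(\N)\to L_p(\M)$ with $ST=\mathrm{id}$. We first replace them by elementary maps.

By Lemma \ref{lem:density}, choose a compression $T'$ of $T$ that is bounded on $L_2$ and close to $T$ as an operator from $L_2$ to $L_p$. Then choose a compression $S'$ of $S$ in the same way, with an error that is small compared with $1/\|T'\|_{L_2\to L_2}$. This makes $\|S'T'-\mathrm{id}\|_{L_2\to L_p}$ as small as we wish. Lemma \ref{lem:density}.i now gives a projection $e\in\M$ such that $\tau(1-e)\le1/8$ and $\|e(S'T'(u)-u)e\|_2\le1/4$ for all unitaries $u$. Since $\tau(u^*eue)\ge3/4$, the map $S''=eS'(\cdot)e$ satisfies $\re\tau(u^*S''T'(u))\ge1/2$.

The map $S''$ is bounded on $L_p$, $L_1$ and $L_2$. Apply Theorem \ref{thm:main} first to $T'$, obtaining an elementary map $T_0$, which is bounded from $\M$ to $\N$. Then apply it to $S''$, obtaining an elementary map $S_0$. With small enough errors,
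\begin{equation}\label{eq:corr}
\re\tau(u^*S_0T_0(u))\ge1/4\qquad(u\in\U(\M)).
\end{equation}

The composition $S_0T_0$ is a finite sum of maps $\alpha_s\theta_s(\cdot)\beta_s$ with $\theta_s=\rho_s\circ\pi_s$. Here $\pi_s$ maps $\M$ to matrices over $\N$, $\rho_s$ maps those to matrices over $\M$, and each of them is a homomorphism or an antihomomorphism. Let $\Sigma$ be the set of $s$ for which they are of the same kind.

Let $(v_s)_{s\in\Sigma}$ be the element of minimal $L_2$-norm in the closed convex hull of the tuples $(u^*\alpha_s\theta_s(u))_{s\in\Sigma}$. Each $v_s$ is a bounded row, and $xv_s=v_s\theta_s(x)$ for all $x\in\M$. Suppose that all the $v_s$ vanish. Choose a random unitary $b$ such that $\E\,b^*\alpha_s\theta_s(b)$ is small for all $s\in\Sigma$, and average \eqref{eq:corr} over $u=bw$. The terms with $s\in\Sigma$ are small, and the others are $O(1/n)$ by Lemma \ref{lem:orth}.i. This contradicts \eqref{eq:corr}.

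Fix $s\in\Sigma$ with $v_s\ne0$ and drop the index. Let $\mathcal P$ be the corner determined by $\pi(1)$, an amplification of $\N$. Replacing $\mathcal P$ by $\mathcal P^{\op}$ if necessary, we may assume that $\pi:\M\to\mathcal P$ and $\rho:\mathcal P\to\Mb_m(\M)$ are homomorphisms. The functional $y\mapsto\tau(v\rho(y)v^*)$ on $\mathcal P$ is positive, normal, nonzero and $\pi(\M)$-central. Let $k$ be its density and $z$ the support of $k$. Both commute with $\pi(\M)$. The map
\[
yk^{1/2}\longmapsto\rho(y)v^*
\]
extends to an isometry of right $\M$-modules from $L_2(\mathcal P)z$ into $L_2(\M)^m$. Thus $L_2(z\mathcal Pz)$ has finite dimension over $\pi(\M)z$. In other words, $\pi(\M)z\subset z\mathcal Pz$ has finite index.

\emph{The last assertion.} Put $X=L_p(\M)$ and $Y=L_p(\N)$. The assumption gives $X\cong X^4$ and $X\cong X^9$. The first relation implies $X^9\cong X^3$. So $X\cong X^3$, and $X^2\cong X^4\cong X$. Likewise $Y^2\cong Y$. If ii holds, the symmetry of commensurability shows that each of $X,Y$ is complemented in the other. Pe\l czy\'nski's decomposition argument then gives $X\cong X\oplus Y\cong Y$. Conversely, $X\cong Y$ implies i.
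\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
We use Theorem \ref{thm:embed}. By Connes' theorem \cite{Con}, every $\II$ subfactor of an amplification of $R$ is isomorphic to $R$, which gives i. Property (T) is stable under amplification, and no $\II$ factor with property (T) embeds into $L(\mathbb F_2)$ \cite{CJ}. This gives ii.

For iii, let $(\N_j)$ be a countable family of $\II$ factors with separable predual. The factor $R\,\overline\otimes\,\overline\bigotimes_j(\N_j\overline\otimes\N_j^{\op})$ contains all amplifications of all the $\N_j$ and of their opposites. By Ozawa's theorem \cite{Oza}, some $\II$ factor $\M$ with separable predual does not embed into it. There is then no nonzero operator from $L_p(\M)$ to any $L_p(\N_j)$. Both assertions follow.
\end{proof}

\section{Technical lemmas}\label{sec:tech}

\subsection{Averages over $W_n$}

\begin{proof}[Proof of Lemma \ref{lem:orth}]
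i. The first average equals $\frac1n\sum_{k,l}\pi(e_{lk})Z\sigma(e_{kl})$. The term indexed by $(k,l)$ has left support under $\pi(e_{ll})$ and right support under $\sigma(e_{kk})$, so the terms are orthogonal. Their norms are $\|\pi(e_{kk})Z\sigma(e_{ll})\|_2$, and the squares add up to at most $\|Z\|_2^2$. The second average is treated in the same way.

ii. Fix $i,j$. Let $\hat A_k,\hat B_m$ be the blocks of $\hat A,\hat B$. Put $A'_{kl}=\E_w\overline{w_{kl}}A'$ and $B'_{lm}=\E_{w'}\overline{w'_{lm}}B'$. The average over $w,w'$ in the pairing is
\[
\sum_{k,l,m}\Tr\big((A'_{kl}\hat B_m^*)(\hat A_k^*B'_{lm})\big).
\]
We have $\sum_m\hat B_m^*\hat B_m\le K^2$ and $\sum_k\hat A_k\hat A_k^*\le K^2$. By the Cauchy--Schwarz inequality, the modulus of the sum is at most
\[
K^2\Big(\sum\|A'_{kl}\|_2^2\Big)^{1/2}\Big(\sum\|B'_{lm}\|_2^2\Big)^{1/2}\le\frac{K^2}n\big(\E_w\|A'\|_2^2\big)^{1/2}\big(\E_{w'}\|B'\|_2^2\big)^{1/2},
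\]
where the last step is Bessel's inequality. Now average over $i,j$.
\end{proof}

\subsection{Double sums in $L_1$}

We use the truncation method of Haagerup and Musat \cite{HM}.

\begin{proof}[Proof of Lemma \ref{lem:L1}]
Let $y$ be an array with $\|\Theta_ly\|_\infty\le1$ for all $l$. By duality, it suffices to find a function $\Phi$ with $\|\Phi\|_\infty\le36$ and $\E\,\e_i\e'_j\Phi=y_{ij}$.

Let $Gy$ act on the $L_2(\N)$-valued functions of the signs. Let $\Pi$ be the projection onto the Walsh polynomials of degree at most one in each of the two families. Write multiplication by $\e_i$ as $c_i+c_i^*$, where $c_i$ removes $\e_i$ from the Walsh monomials that contain it and annihilates the others. Then $\sum c_i^*c_i$ is the degree operator. Define $c_j'$ in the same way.

This splits $Gy$ into four terms. Each is the product of a row of creation operators, one of the matrices $\Theta_ly$, and a column of annihilation operators, where the row or the column may be absent. On the range of $\Pi$, the terms involving $c_i^*c_j'^*$, $c_i^*c'_j$, $c_ic_j'^*$ and $c_ic'_j$ therefore have norms at most $2,\sqrt2,\sqrt2$ and $1$. Hence $\|(Gy)\Pi\|\le6$, and likewise $\|(Gy)^*\Pi\|\le6$.

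Truncate the singular values of $Gy$ at $18$, and write $Gy=\Phi_0+D$ with $\|\Phi_0\|_\infty\le18$. Since $(t-18)_+\le t^2/72$, for unit vectors $\xi,\eta$ in the range of $\Pi$ we have
\[
|\langle D\eta,\xi\rangle|\le\big\||D|^{1/2}\eta\big\|\,\big\||D^*|^{1/2}\xi\big\|\le36/72=1/2 .
\]
Let $z_{ij}=\E\,\e_i\e'_jD$. Each $\Theta_lz$ is a corner of $\Pi D\Pi$, so it has norm at most $1/2$. Repeat the construction with $z$ and sum the resulting geometric series.
\end{proof}

\subsection{Change of density}

\begin{proof}[Proof of Lemma \ref{lem:density}]
i. Put $\ell(y)=\tau\log(1+y^*y)$. This function is continuous on $L_p(\N)$, and $\ell(y)\le\frac2p\|y\|_p^p$. For bounded $x,y$ and $Y=y+\zeta x$, differentiation gives
\[
\partial_\zeta\partial_{\bar\zeta}\,\ell(Y)=\big\|(1+YY^*)^{-1/2}x(1+Y^*Y)^{-1/2}\big\|_2^2=:\omega(\zeta).
\]
By Green's formula,
\[
\int_0^{2\pi}\ell(y+re^{i\vartheta}x)\frac{d\vartheta}{2\pi}-\ell(y)=\frac2\pi\int_{|\zeta|<r}\omega(\zeta)\log\frac r{|\zeta|}\,d\mathrm{Area}(\zeta).
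\]
The operator inside the norm is continuous in $(x,Y)$ for convergence in measure, and the $L_2$-norm is lower semicontinuous. By approximation and Fatou's lemma, the formula therefore holds with $\ge$ for all $x,y\in L_p$. A second use of Fatou's lemma gives
\begin{equation}\label{eq:hess}
\omega(0)\le\liminf_{r\to0}\frac1{r^2}\Big(\int_0^{2\pi}\ell(y+re^{i\vartheta}x)\frac{d\vartheta}{2\pi}-\ell(y)\Big).
\end{equation}

Let $\eta=\delta/6$, and normalise $V$ so that $\frac2p\|V\|^p=\eta$. The function $\psi(h)=\ell(Vh)-\eta\|h\|^2$ is continuous and bounded above, and $\psi(0)=0$. The Borwein--Preiss variational principle in Hilbert space \cite{BP} gives $h_0,h_1\in H$ such that $\psi(h_0)\ge-\eta$ and $\psi-\eta\|\cdot-h_1\|^2$ attains its maximum at $h_0$.

The first condition gives $\|h_0\|^2\le\|h_0\|^p+1$. So $\|h_0\|\le2$, and $y=Vh_0$ satisfies $\ell(y)\le2\eta$. The second condition and \eqref{eq:hess} give, for every $h\in H$,
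\[
\big\|(1+yy^*)^{-1/2}V(h)(1+y^*y)^{-1/2}\big\|_2^2\le2\eta\|h\|^2 .
\]
Take $e=\Ind_{[0,1]}(|y|)\wedge\Ind_{[0,1]}(|y^*|)$. Then $\tau(1-e)\le2\ell(y)/\log2\le\delta$ and $\|eV(h)e\|_2^2\le8\eta\|h\|^2$.

ii. Put $m(t)=\sup_{\|h\|\le1}\int_0^t\mu(Vh)^p$ and $\rho=\lim_{t\to0}m(t)$. Since $\|V-eV(\cdot)e\|^p\le2m(\tau(1-e))$, it suffices to show that $\rho=0$.

Fix $\e>0$. Choose $t_0$ with $m(t_0)\le\rho+\e$, and $\|h_1\|\le1$ with $\int_0^{t_0}\mu(Vh_1)^p\ge\rho-\e$. Then choose $t_1<t_0/2$ with $\int_0^{2t_1}\mu(Vh_1)^p\le\e$, and $\|h_2\|\le1$ with $\int_0^{t_1}\mu(Vh_2)^p\ge\rho-\e$. It follows that $\int_{t_1}^{t_0}\mu(Vh_2)^p\le2\e$. Changing the sign of $h_2$ if necessary, we have $\|h_1+h_2\|^2\le2$.

Let $y=V(h_1+h_2)$. Subadditivity gives $\int_0^{t_1}\mu(y)^p\ge\rho-2\e$. The inequality $\mu_t(y)^p\ge\mu_{2t}(Vh_1)^p-\mu_t(Vh_2)^p$ gives $\int_{t_1}^{t_0}\mu(y)^p\ge\rho/2-3\e$. Therefore
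\[
\tfrac32\rho-5\e\le2^{p/2}(\rho+\e).
\]
Since $2^{p/2}<3/2$ and $\e$ is arbitrary, $\rho=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} J. M. Borwein and D. Preiss. A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions. \emph{Trans. Amer. Math. Soc.} 303 (1987).

\bibitem{Cad} L. Cadilhac. Noncommutative Khintchine inequalities in interpolation spaces of $L_p$-spaces. arXiv:1809.06091.

\bibitem{Con} A. Connes. Classification of injective factors. \emph{Ann. of Math.} 104 (1976).

\bibitem{CJ} A. Connes and V. Jones. Property T for von Neumann algebras. \emph{Bull. London Math. Soc.} 17 (1985).

\bibitem{EGOW} K. Efremenko, A. Garg, R. Oliveira and A. Wigderson. Barriers for rank methods in arithmetic complexity. \emph{Innovations in Theoretical Computer Science} (2018).

\bibitem{FK} T. Fack and H. Kosaki. Generalized $s$-numbers of $\tau$-measurable operators. \emph{Pacific J. Math.} 123 (1986).

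\bibitem{HM} U. Haagerup and M. Musat. On the best constants in noncommutative Khintchine-type inequalities. \emph{J. Funct. Anal.} 250 (2007).

\bibitem{HP} U. Haagerup and G. Pisier. Bounded linear operators between $C^*$-algebras. \emph{Duke Math. J.} 71 (1993).

\bibitem{HRS} U. Haagerup, H. P. Rosenthal and F. A. Sukochev. Banach embedding properties of non-commutative $L^p$-spaces. \emph{Mem. Amer. Math. Soc.} 163 (2003).

\bibitem{Jon} V. F. R. Jones. Index for subfactors. \emph{Invent. Math.} 72 (1983).

\bibitem{Kal78} N. J. Kalton. The endomorphisms of $L_p$ $(0\le p\le1)$. \emph{Indiana Univ. Math. J.} 27 (1978).

\bibitem{Kal05} N. J. Kalton. Rademacher series and decoupling. \emph{New York J. Math.} 11 (2005).

\bibitem{Kwa} S. Kwapie\'n. On the form of a linear operator in the space of all measurable functions. \emph{Bull. Acad. Polon. Sci.} 21 (1973).

\bibitem{LP} F. Lust-Piquard. In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$. \emph{C. R. Acad. Sci. Paris} 303 (1986).

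\bibitem{LPP} F. Lust-Piquard and G. Pisier. Noncommutative Khintchine and Paley inequalities. \emph{Ark. Mat.} 29 (1991).

\bibitem{Mau} B. Maurey. Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$. \emph{Ast\'erisque} 11 (1974).

\bibitem{Nik} E. M. Nikishin. Resonance theorems and superlinear operators. \emph{Russian Math. Surveys} 25 (1970).

\bibitem{Oza} N. Ozawa. There is no separable universal $\II$-factor. \emph{Proc. Amer. Math. Soc.} 132 (2004).

\bibitem{Pas} W. L. Paschke. Inner product modules over $B^*$-algebras. \emph{Trans. Amer. Math. Soc.} 182 (1973).

\bibitem{PR} G. Pisier and \'E. Ricard. The non-commutative Khintchine inequalities for $0<p<1$. \emph{J. Inst. Math. Jussieu} 16 (2017).

\bibitem{PX} G. Pisier and Q. Xu. Non-commutative $L^p$-spaces. In \emph{Handbook of the Geometry of Banach Spaces}, Vol.~2. North-Holland, 2003.

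\bibitem{Pop} S. Popa. Strong rigidity of $\II$ factors arising from malleable actions of $w$-rigid groups, I. \emph{Invent. Math.} 165 (2006).

\bibitem{PV} S. Popa and S. Vaes. Vanishing of the continuous first cohomology for $\II$ factors. \emph{Int. Math. Res. Not.} (2015).

\bibitem{She} D. Sherman. Noncommutative $L^p$ structure encodes exactly Jordan structure. \emph{J. Funct. Anal.} 221 (2005).

\bibitem{SX} F. A. Sukochev and Q. Xu. Embedding of non-commutative $L^p$-spaces: $p<1$. \emph{Arch. Math.} 80 (2003).

\bibitem{Yea} F. J. Yeadon. Isometries of non-commutative $L^p$-spaces. \emph{Math. Proc. Cambridge Philos. Soc.} 90 (1981).

\end{thebibliography}

\end{document}
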